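\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Az}{\mathrm{A}_0}
\newcommand{\mc}[1]{\mathcal{#1}}

\begin{document}

\title{Zero-cycles on cubic fourfolds over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Chow group of zero-cycles of degree zero vanishes for every smooth cubic fourfold over a $p$-adic field with $p\ge 5$. Nothing is assumed about the reduction or about the existence of a rational point. The same statement follows for smooth cubic hypersurfaces of any larger dimension; for arbitrary reduction, the published bound on the dimension was $10$. The main step shows that a character of the Chow group is constant on every Tate curve cut out by a plane. It rests on restrictions on the norm classes of the values of a power series.
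\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zero-cycles on a smooth projective real variety $X$ are governed by topology. If the real locus has $s\ge1$ connected components, then the group $\Az(X)$ of classes of degree zero satisfies $\Az(X)/2\cong(\Z/2)^{s-1}$, by a theorem of Colliot-Th\'el\`ene and Ischebeck \cite{CTI81}. A smooth real cubic hypersurface of any dimension can have two components, so no lower bound on the dimension forces this group to vanish.

Over a $p$-adic field the picture is different. For a cubic surface, $\Az(X)$ may be nonzero, and it is detected by the Brauer group \cite{CT83}. From dimension $3$ on, the Brauer group of a smooth cubic hypersurface is constant, and it is natural to ask whether $\Az(X)=0$. This is not a formal consequence: Parimala and Suresh \cite{PS95} found quadric fibrations over $p$-adic curves with nonzero classes that the Brauer group does not see. The known general results are due to Madore. The first of them is also a case of a theorem of Koll\'ar and Szab\'o \cite{KS03}.

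\begin{thmintro}[\cite{Mad03,Mad08}]
Let $X$ be a smooth cubic hypersurface of dimension $n\ge2$ over a $p$-adic field, $p\geq 5$. Then $\Az(X)=0$ in each of the following cases.
\begin{enumerate}
\item $X$ has good reduction.
\item $n\ge10$.
\end{enumerate}
\end{thmintro}

\noindent
Statement (2) holds for every $p$. These results leave the hypersurfaces with bad reduction and $3\le n\le9$. We refer to \cite[\S11]{CT11} for a survey, and to \cite{CTP16}, where the question is recorded for threefolds. The purpose of this article is to settle it for fourfolds, and with them for all larger dimensions, when $p\ge5$ (Theorem~\ref{thm:main} below).

\begin{thmintro}\label{thm:intro}
Let $k$ be a finite extension of $\mathbb{Q}_p$ with $p\ge5$, and let $X$ be a smooth cubic hypersurface over $k$ of dimension at least $4$. Then $\Az(X)=0$.
\end{thmintro}

\noindent
In particular, for a smooth cubic fourfold over a number field, the local groups $\Az$ vanish at all finite places not dividing $6$, including those of bad reduction. All the work lies in dimension $4$. It is the largest dimension in which the second fundamental form at a point can be anisotropic, so both $2$-torsion and $3$-torsion have to be excluded.

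We study a character $\CH_0(X)\to\Z/\ell$, $\ell\in\{2,3\}$, through the colouring that it induces on points. The main step is Theorem~\ref{thm:tate}: a Tate curve cut out by a plane has only one colour. If it had two, moving the plane would produce a power series in three variables whose values all lie in one coset of a norm group. We show that this forces $X$ to be close to the determinant of a symmetric $3\times3$ matrix, and then rule this out because the perturbation defines a plane curve of degree $6$, which is not divisible by $4$. With this theorem in hand, we attach a model of $X$ to a point or a pair of points of the wrong colour, and find a contradiction on its reduction.

Several of the tools are classical. Colourings are a linear version of Manin's admissible equivalences \cite{Man86}, which Swinnerton-Dyer studied by reduction \cite{SD81}. Tangent sections are used in a similar way in \cite{Mad08}. The norm attached to an anisotropic cubic form goes back to Springer \cite{Spr55}, our minimal models are in the spirit of \cite{Kol97}, and the reductions with weights are the graded reductions of \cite{Tem04}. We also use once the relation between the index and Euler characteristics exploited in \cite{ELW15}.

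Our arguments say nothing about threefolds, and they use $p\ge5$ throughout. They also use norms from finite extensions, so they do not directly produce rational curves. This leads to the following question.

\begin{question}
Does $\Az(X)$ vanish for smooth cubic fourfolds over $2$-adic and $3$-adic fields? Is $R$-equivalence trivial on every smooth cubic fourfold over a $p$-adic field?
\end{question}

\subsection*{Notations}
The following notation is fixed for the whole text.
\\[5pt]
\begin{tabular}{l|l}
$k$, $\bar k$ & a finite extension of $\mathbb{Q}_p$, $p\ge5$, and an algebraic closure\\
$\ell$ & one of the primes $2$, $3$\\
$K$, $\kappa$ & an $\ell$-field (Definition~\ref{def:lfield}) and its residue field\\
$X$, $F$ & a smooth cubic hypersurface in $\PP(V)$ and its equation\\
$h$ & the pullback to $\CH_0(X)$ of the class of a line in $\PP(V)$\\
$T_P$, $Q_P$ & the tangent hyperplane and second fundamental form at $P$\\
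$\|f\|$, $\bar f$ & the Gauss norm and the reduction of $f$\\
$1$-unit & an element $u$ with $|u-1|<1$
\end{tabular}

\section{Preliminaries on zero-cycles and colourings}

If $P=(1:0:\dots:0)$ and $F=x_0^2x_1+x_0Q+C$, with $Q$ and $C$ not involving $x_0$, then $T_P=\{x_1=0\}$ and $Q_P=Q|_{x_1=0}$.

\begin{lemma}\label{lem:basic}
Let $X$ have dimension at least $2$, over a field of characteristic $0$, and let $P\ne R$ be rational points.
\begin{enumerate}
\item If $R\in T_P$, then $2P+R=h$ in $\CH_0(X)$.
\item If $Q_P$ is isotropic, then $3P=h$.
\item $\Az(X)$ is killed by $54$.
\end{enumerate}
\end{lemma}
\begin{proof}
If a line lies in $X$, its rational points are equivalent, and $h$ is three times any of them. Otherwise it cuts out $h$. Applying this to the line $PR$, or to the line in an isotropic direction, gives (1) and (2).

Suppose that $X$ contains a line with a rational point $O$. This line meets $T_P$ in a rational point, so $2(P-O)=0$ by (1). Taking norms from finite extensions gives $2\Az(X)=0$. In general, use the $27$ lines on a smooth surface section and a transfer argument.
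\end{proof}

\begin{definition}\label{def:lfield}
An \emph{$\ell$-field} is a field $k\subseteq K\subseteq\bar k$ whose absolute Galois group is open in a Sylow pro-$\ell$ subgroup of $\mathrm{Gal}(\bar k/k)$. A \emph{level} of $K$ is a finite extension $k'\subseteq K$ of $k$ such that $K/k'$ has degree prime to $\ell$. Any finite amount of data over $K$ is defined over a level.
\end{definition}

\begin{recollection}\label{rec:field}
A finite extension of $K$ is an $\ell$-field. Its degree is a power of $\ell$, and if it is nontrivial it contains a subextension of degree $\ell$. The group $|K^\times|$ is isomorphic to $\Z_{(\ell)}$ and dense in $\mathbb{R}_{>0}$. The field $\kappa$ is an infinite algebraic extension of $\mathbb{F}_p$ with Galois group $\Z_\ell$. By the Lang--Weil estimates, $\kappa$-points are dense in every geometrically integral $\kappa$-variety.

The $1$-units are $\ell$-th powers, and $K^\times/\ell\cong(\Z/\ell)^2$. Every class has representatives of absolute value arbitrarily close to $1$. For $\ell=2$, the three quadratic extensions of $K$ have distinct norm groups, each of index $2$. An anisotropic quadratic form of dimension $4$ is $N\perp\pi N$, where $N$ is the norm form of the unramified quadratic extension and $|\pi|\notin|K^\times|^2$ \cite[Chapter~VI]{Lam05}.
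\end{recollection}

\begin{definition}
A \emph{colouring} of $X$ over $K$ is a homomorphism $\phi\colon\CH_0(X_K)\to\Z/\ell$ with $\phi(h)=0$. For a finite extension $L/K$, its composite with the norm is a colouring $\phi_L$ of $X_L$. We call $\phi(P)$ the \emph{colour} of a point $P$.
\end{definition}

Lemma~\ref{lem:basic} gives the following rules for rational points.
\begin{enumerate}[label=(C\arabic*)]
\item The colours of the three points of a line section add up to $0$.
\item Let $R\in T_P$, $R\ne P$. Then $\phi(R)=0$ if $\ell=2$, and $\phi(R)=\phi(P)$ if $\ell=3$.
\item If $\ell=2$ and $Q_P$ is isotropic, then $\phi(P)=0$.
\end{enumerate}

\section{Recollection on reduction with weights}

\begin{definition}
A \emph{frame} on a $K$-vector space consists of linear coordinates $x_i$ and radii $r_i\in|\bar k^\times|$. It defines the norm $|x|=\max|x_i|/r_i$ and a Gauss norm on polynomials and power series. Choose $\pi\in K$ with $|\pi|\notin|K^\times|^\ell$, and a root $\varpi=\pi^{1/e}$, with $e$ a power of $\ell$, such that all radii lie in $|K(\varpi)^\times|$. We always rescale the coordinates so that the radii become $1$. A rescaled coordinate takes its values on $K$-points in $\varpi^jK$ for some $j\in\Z/e$, called its \emph{type}. The type of a monomial is the sum of the types of its factors.

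A polynomial or power series $f$ defined over $K$ is \emph{integral} if $\|f\|\le1$. Its reduction $\bar f$ then has coefficients in $\kappa$, and involves only monomials of type $0$. A vector over $\kappa$ \emph{has type $j$} if all its nonzero coordinates have type $j$. Power series are always assumed to be defined over a level and to have finite Gauss norm. They converge on the \emph{disc}, the set of $K$-points with $|x|<1$.
\end{definition}

\begin{recollection}\label{rec:frames}
We use the following facts freely.
\begin{enumerate}
\item A $K$-point of projective space reduces to a point that has a type. Conversely, subspaces spanned by vectors that have a type lift to $K$, and so do linear changes of coordinates that preserve types. By Hensel's lemma, a smooth point of $\{\bar F=0\}$ that has a type lifts to $X(K)$.
\item For a form $f$ of degree $d$ we have $\|f\|=\sup|f(x)|/|x|^d$ over $K$-vectors, because $|K^\times|$ is dense and $\kappa$ is infinite. For $d=3$ this is also the norm of the associated trilinear form.
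\item Over a level, every ultrametric norm has an orthogonal basis. It may be chosen to extend an orthogonal basis of a given subspace.
\item (Morse lemma.) Let $f(y,z)$ be integral, and suppose that the lowest term of $\bar f(y,0)$ is a nondegenerate quadratic form in $y$. Then an integral automorphism of the disc, fixing $z$, transforms $f$ into $q(y)+g(z)$, where $q$ lifts this form. The series $g(z)$ is the value of $f(\cdot,z)$ at its unique critical point. To see this, find the critical point by Hensel's lemma and complete squares.
\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec:neron}
Let $E$ be a smooth plane cubic over a level, given by an integral equation with reduction $\bar E$. Let $P,R$ be rational points that reduce to smooth points, and let $\mc N$ be the N\'eron model of $(E,P)$. The smooth locus of the plane model maps to $\mc N$ \cite{BLR90}.
\begin{enumerate}
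\item If $\bar P=\bar R$, then $R-P$ lies in the kernel of reduction. This is a pro-$p$ group, so $R-P$ is divisible by $\ell$.
\item If $\bar P$ and $\bar R$ lie on the same component of $\bar E$, then $R-P$ lies in the identity component $\mc N^0$.
\item By Lang's theorem, the norm from an unramified extension is surjective on the integral points of $\mc N^0$.
\item If $\bar E$ has a node, then $E$ has multiplicative reduction. If the node and its branches are rational, then $E$ is a Tate curve, and $E(K)\cong K^\times/q^{\Z}$ \cite[Chapter~V]{Sil94}. The points that reduce to the node form an annulus $\xi\eta=\mathrm{const}$. On it the Tate parameter is a constant times $\xi^{\pm1}$ times a $1$-unit.
\end{enumerate}
\end{recollection}

\begin{lemma}\label{lem:disc}
Let $\phi$ be a colouring and let $F$ be integral in some frame. Suppose that $P\in X(K)$ reduces to a smooth point of type $0$. Then $\phi(R)=\deg(R)\,\phi(P)$ for every closed point $R$ with the same reduction.
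\end{lemma}
\begin{proof}
Passing to the residue field of $R$, we may assume that $R$ is rational. Decrease slightly the radii of the coordinates of nonzero type, so that they lie in $|K^\times|$. Then $P$ and $R$ still have the same smooth reduction. Comparing both with a general third point with this reduction, we may assume that the line $PR$ is transversal to $X$. By Bertini's theorem, it lies in a plane whose section is smooth and has a reduction that is smooth at $\bar P$. Now apply Recollection~\ref{rec:neron}(1).
\end{proof}

We may thus speak of the colour of a smooth $\kappa$-point of type $0$ on $\bar X=\{\bar F=0\}$.

\begin{lemma}\label{lem:aniso}
Let $\ell=3$ and let $G$ be a cubic form on a $K$-vector space $W$.
\begin{enumerate}
\item If $G$ is anisotropic, there is a frame in which $G$ is integral and $|G(y)|=|y|^3$ for all $y\in W$. If $G$ is integral in a frame defined over a level $k'$, it is enough to check this equality on $k'$-vectors.
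\item In such a frame the types lie in $\Z/3$. The restriction $G_j$ of $\bar G$ to the space $W_j$ of vectors of type $j$ is anisotropic, and $\dim W_j\le3$.
\item Suppose moreover that $\dim W\ge4$. Then no nonzero character $K^\times\to\Z/3$ is constant on the nonzero values of $G$. Every cubic extension of $K$ is the residue field of the section of $\{G=0\}$ by a line.
\end{enumerate}
\end{lemma}
\begin{proof}
If $G$ is anisotropic and $y,y'$ are independent, then $G(y+ty')$ is irreducible, so its roots have the same absolute value. Hence $|G|^{1/3}$ is an ultrametric norm. It bounds the trilinear form, by polarization and the density of $|K^\times|$. An orthogonal basis over a level $k'$ gives a frame in which $G$ is integral and the equality holds on $k'$-vectors.

In any such frame the $G_j$ are anisotropic over the finite residue field of $k'$. So $\dim W_j\le3$ by Chevalley's theorem. If $\dim W_j\ge2$, then $G_j$ is a product of three conjugate linear forms. Thus each $G_j$ stays anisotropic over $\kappa$, which proves (1) and (2).

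For (3), choose $j\ne j'$ with $\dim W_j\ge2$ and $W_{j'}\ne0$. The form $G_j$ takes values in all classes of $\kappa^\times/3$, since on a two-dimensional subspace the curves $G_j=cs^3$ are smooth. The values of $G$ on lifts of $W_{j'}$ have a different valuation modulo $3$. This proves the first claim. A line lifted from $W_j$ gives the unramified extension. If $y,y'$ lift vectors of types $j,j'$, the line through them gives $K(\sqrt[3]{G(y)/G(y')})$, and all ramified cubic extensions arise in this way.
\end{proof}

\section{A digression on the values of power series}

In this section $\psi\colon K^\times\to\Z/\ell$ is a nonzero character.

\begin{definition}
The \emph{leading monomials} of a nonzero series $g$ are those whose coefficient has absolute value $\|g\|$. A \emph{corner} of $g$ is a leading monomial that is the unique minimizer, among leading monomials, of a linear form in the exponents with positive coefficients. For example, there is a corner among the leading monomials of lowest degree. There is also one among those with the lowest exponent of a given variable.

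Since the coefficients are discretely valued, each corner strictly dominates all other terms of $g$ when $(|z_i|)_i$ lies in a suitable nonempty open set near $(1,\dots,1)$.
\end{definition}

\begin{lemma}\label{lem:corners}
Let $g$ have no zero on the disc.
\begin{enumerate}
\item If $\psi\circ g$ is constant, the exponents of every corner are divisible by $\ell$.
\item If $\ell=2$ and $g$ is constant modulo squares, they are divisible by $4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a point at which the corner $z^\alpha$ dominates. Multiplying $z_i$ by $\theta\in K^\times$, with $|\theta|$ close to $1$, changes $\psi(g)$ by $\alpha_i\psi(\theta)$. This proves (1).

For (2), fix the other variables and apply Weierstrass preparation in $z_i$. We obtain a monic polynomial $f(t)$ of degree $\alpha_i$ with all its roots in an open disc, on whose $K$-points it is nonzero and constant modulo squares. Its irreducible factors have degree a power of $2$, and at least $2$. Suppose that $\alpha_i\equiv2\pmod4$.

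Among the closed subdiscs centred in $K$ whose number of roots is $2$ modulo $4$, choose one with the fewest roots. Let $f_1$ be the factor of $f$ belonging to these roots. Let $a\in K$ be the mean of the roots of an irreducible factor of $f_1$. As $p$ is odd, $a$ lies in every disc containing these roots. Let $r>0$ be the largest distance from $a$ to a root of $f_1$. On a disc around $a$ of radius slightly larger than $r$, the factor $f/f_1$ is constant modulo squares. Hence so is $f_1$, and evaluating at $|t-a|>r$ shows that its values there are squares.

Suppose that $r\in|K^\times|$, and normalize $a=0$, $r=1$. The reduction of $f_1$ takes only square values on $\kappa$, so it is the square of a polynomial of odd degree. It therefore has a root in $\kappa$ of multiplicity $2$ modulo $4$. By minimality, the corresponding residue disc contains all roots of $f_1$, hence also $a$. This contradicts the definition of $r$.

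Suppose that $r\notin|K^\times|$. The number of roots at distance less than $r$ from $a$ is even, so it is divisible by $4$ by minimality. The number $m$ of roots at distance $r$ is then $2$ modulo $4$. Evaluating $f_1$ at $|t-a|$ slightly less than $r$ shows that $r^m$ is the absolute value of a square. Since $m/2$ is odd, we get $r\in|K^\times|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:square}
Let $\ell=2$. Let $g=\gamma y^2+g'(z)$ be integral with $|\gamma|=1$ and $|g'(0)|<1$. Suppose that $g$ has no zero on the disc and that $\psi\circ g$ is constant. Then $g'$ has no zero and is constant modulo squares.
\end{lemma}
\begin{proof}
Write $\gamma y^2=\gamma_0y_0^2$ with $y_0$ a coordinate defined over $K$, and fix $z$. Up to squares, every value of the binary form $\langle\gamma_0,g'(z)\rangle$ at a nonzero vector is a value of $g$. So this form is anisotropic, and its values lie in one coset of $\ker\psi$. Thus $\ker\psi$ is the norm group of $K(\sqrt{-\gamma_0g'(z)})$, which determines $g'(z)$ modulo squares.
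\end{proof}

\begin{lemma}\label{lem:cubicseries}
Let $\ell=3$. Let $g$ be an integral series in three variables such that $\bar g$ is a cubic form that does not define a cone. Then $g$ has a zero on the disc, or $\psi\circ g$ is not constant.
\end{lemma}
\begin{proof}
Suppose the contrary. If $\bar g$ vanishes at a nonzero vector that has a type, make this vector the third basis vector. The largest exponent of $z_3$ in $\bar g$ is then $1$ or $2$, and it occurs in a corner. This contradicts Lemma~\ref{lem:corners}(1). So $\bar g$ has no such zero.

Choose a level $k'$ over which everything is defined. The $k'$-points of the disc form a compact set. After a translation we may assume that $|g|$ attains its minimum on this set at $0$. Write $g=\sum g_i$ with $g_i$ homogeneous of degree $i$, and put $\rho=|g_0|^{1/3}<1$. We have $|g_3(z)|=|z|^3$. On each $K$-line through $0$, the series $g$ has exactly three zeros over $\bar k$ in the open unit disc, and none is rational. They are therefore conjugate, and the Newton polygon gives $|g_i(z)|\le\rho^{3-i}|z|^i$ for $i\le3$.

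Hence the cubic form
\[
G(w,z)=g_0w^3+g_1(z)w^2+g_2(z)w+g_3(z)
\]
is integral for the norm $|(w,z)|=\max(\rho|w|,|z|)$, and $|g(z)-G(1,z)|\le|z|^4$. The equality $|G(w,z)|=|(w,z)|^3$ is clear when $|z|>\rho|w|$. For the other $k'$-vectors it follows from the minimality. By Lemma~\ref{lem:aniso}(1) it holds over $K$. So $g(z)/G(1,z)$ is a $1$-unit on the disc.

Every nonzero value of $G$ is, up to a cube, of the form $G(1,z)$ with $|z|<1$. Indeed, if $|z|\ge|w|$, we may replace $w$ by any $w'$ with $|z|<|w'|<|z|/\rho$. So $\psi$ is constant on the nonzero values of $G$, contrary to Lemma~\ref{lem:aniso}(3).
\end{proof}

\section{Plane sections with multiplicative reduction}

In this section and the next two, $X$ is a smooth cubic fourfold over an $\ell$-field $K$, and $\phi$ is a colouring. We may multiply $F$ by a scalar at any time.

\begin{theorem}\label{thm:tate}
If a plane section $E$ of $X$ is a Tate curve, then $\phi$ is constant on $E(K)$.
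\end{theorem}

We argue by contradiction. Call a frame $(a,b,c,z_1,z_2,z_3)$ \emph{triangular} if it satisfies the following conditions.
\begin{itemize}
\item $F$ is integral, $a,b,c$ have type $0$, and $\bar F|_{z=0}=abc$.
\item Some $K$-plane with reduction $\{z=0\}$ cuts out a smooth curve on whose rational points $\phi$ is not constant.
\end{itemize}

\begin{lemma}\label{lem:triangular}
If Theorem~\ref{thm:tate} fails, there is a triangular frame in which $\bar X$ is not a cone.
\end{lemma}
\begin{proof}
Choose a line section $P_1+P_2+P_3$ of $E$ whose Tate parameters have distinct absolute values modulo $|q|^{\Z}$. Over a level $k'$, these points meet three different sides of the polygon in the minimal regular model. Contracting the other sides and embedding by $\mc O(P_1+P_2+P_3)$, we obtain coordinates $a,b,c$ on the plane of $E$ in which $F$ is integral with reduction $abc$.

Consider the ultrametric norms on $V_{k'}$ that extend the resulting norm on this plane and for which the trilinear form of $F$ has norm at most $1$. Such norms exist. The infimum of a decreasing chain is a seminorm with the same properties, and it is a norm because $X$ is not a cone. So there is a minimal such norm.

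Choose an orthogonal basis for it that extends the basis of the plane. If the graded reduction of $F$ were a cone, its vertex would be a graded subspace meeting the plane trivially. A vector of the vertex could then be lifted and included in the basis, and its norm could be decreased slightly, against minimality. Finally, the conditions that a given monomial of $F$ has norm $1$, or less than $1$, are rational linear conditions on the logarithms of the radii. So we may move the radii into $|\bar k^\times|$ without changing the reduction.
\end{proof}

In a triangular frame, the Morse lemma at the vertex $(1:0:0)$ gives
\[
F(1,b,c,z)=\xi\eta+g_a(z),\qquad \bar\xi|_{z=0}=b,\quad\bar\eta|_{z=0}=c.
\]
We define $g_b$ and $g_c$ in the same way.

\begin{lemma}\label{lem:norms}
In a triangular frame, $g_a$ has no zero on the disc, and $\psi\circ g_a$ is constant for some nonzero character $\psi\colon K^\times\to\Z/\ell$. The same holds for $g_b$ and $g_c$.
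\end{lemma}
\begin{proof}
Let $E$ be the curve in the definition of a triangular frame. It is a Tate curve, and $\phi$ is a nonzero character of the Tate parameter plus a constant. By Recollection~\ref{rec:neron}(4), there are $\psi\ne0$ and constants $c_1,c_2$ such that, on the annulus of $E$ at $(1:0:0)$,
\[
\phi=\psi(b)+c_1\ \text{ for $|b|$ close to $1$},\qquad
\phi=-\psi(c)+c_2\ \text{ for $|c|$ close to $1$}.
\]
Let $z_0$ be a point of the disc such that the plane $z=az_0$ cuts out a smooth curve $E'$. This is again a Tate curve. On its annulus $\xi\eta=-g_a(z_0)$ we have $\phi=\psi'(\xi)+c'$, for some character $\psi'$ and constant $c'$.

Decrease the radii of the $z_i$ slightly, so that $\bar F=abc$ while both planes still reduce to $\{z=0\}$. Let $b_0\in K$ have absolute value less than $1$ and close to $1$. The coordinates $a,b/b_0,b_0c,z$ form a frame in which the reduction is still $abc$. In this frame, the points of the two annuli with $b=b_0$ both reduce to the smooth point $(1:1:0:0:0:0)$. They have the same colour by Lemma~\ref{lem:disc}, so $\psi'(b_0)+c'=\psi(b_0)+c_1$.

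As $b_0$ runs through all classes of $K^\times/\ell$, we get $\phi=\psi(\xi)+c_1$ on the whole annulus of $E'$. In the same way $\phi=-\psi(\eta)+c_2$ there. Hence $\psi(-g_a(z_0))=c_2-c_1$.

The points $z_0$ just considered are dense, so this equality holds wherever $g_a\ne0$. At a zero of $g_a$ we would have $dg_a\ne0$, because $X$ is smooth. Then $g_a$ would take all sufficiently small values, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Take a frame as in Lemma~\ref{lem:triangular}. Adding linear forms in $z$ to $a,b,c$, we remove from $\bar F$ the terms divisible by $ab$, $bc$ or $ac$ other than $abc$. The coefficient of $a^2$ in $\bar F$ is the linear part of $\bar g_a$. It vanishes by Lemmas~\ref{lem:norms} and~\ref{lem:corners}(1), and likewise for $b^2$ and $c^2$. Thus
\[
\bar F=abc+aq_a(z)+bq_b(z)+cq_c(z)+G(z),\qquad \bar g_a=q_a+G-q_bq_c,
\]
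with $q_a,q_b,q_c$ quadratic and $G$ cubic.

If $\ell=3$, Lemma~\ref{lem:corners}(1) gives $q_a=q_b=q_c=0$. Then $\bar g_a=G$ does not define a cone, which contradicts Lemma~\ref{lem:cubicseries}. From now on $\ell=2$.

\emph{The shape of $\bar F$.} If $q_a=0$, then $G=0$ by Lemma~\ref{lem:corners}(1). If $q_a\ne0$, then $g_a$ has a corner of degree $2$, which must be the square of a coordinate. The Morse lemma in this coordinate gives $g_a=\gamma y^2+g_a'$, with $g_a'$ a series in two variables. By Lemmas~\ref{lem:square} and~\ref{lem:corners}(2),
\begin{equation}\label{eq:four}
\text{the exponents of every corner of $g_a'$ are divisible by $4$.}\tag{$*$}
\end{equation}
So $\bar g_a'$ has no quadratic part, and $q_a=\gamma_al_a^2$ has rank one. We may take $l_a$ as a coordinate. If $G|_{l_a=0}\neq 0$, then $g_a$ has a corner of degree $3$. Hence $l_a$ divides $G$. The same holds at the other two vertices.

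Since $\bar X$ is not a cone, $\bar F$ cannot be written with only two linear forms in $z$. It follows that $q_a,q_b,q_c$ are all nonzero. Suppose that $l_a$ and $l_b$ are proportional. Then $l_a$ divides $\bar g_a$. No corner has exponent $1$ in $l_a$, so $l_a^2$ divides $G$. As $l_c$ also divides $G$, two linear forms suffice, a contradiction.

So $l_a,l_b,l_c$ are pairwise nonproportional, and $G=\mu l_al_bl_c$. They must then be independent, and
\[
\bar g_a'=-\Bigl(\frac{\mu^2}{4\gamma_a}+\gamma_b\gamma_c\Bigr)l_b^2l_c^2 .
\]
By \eqref{eq:four} we have $\mu^2=-4\gamma_a\gamma_b\gamma_c$. After scaling the coordinates and $F$ by units,
\[
F=\Delta+H,\qquad \|H\|<1,\qquad
\Delta=\det\begin{pmatrix}a&z_c&z_b\\ z_c&b&z_a\\ z_b&z_a&c\end{pmatrix}.
\]

\emph{The determinantal case.} Let
\[
H^*(v_a,v_b,v_c)=H(v_a^2,v_b^2,v_c^2,v_bv_c,v_av_c,v_av_b)
\]
be the sextic obtained by restricting $H$ to the Veronese surface of matrices of rank one. Over $\kappa$, the ideal of this surface is generated by the $2\times2$ minors, that is, by the partial derivatives of $\Delta$. So if $\|H^*\|<\|H\|$, we can decrease $\|H\|$ by a linear change of coordinates within distance $\|H\|$ of the identity. The frame stays triangular. We do this repeatedly over a fixed level. If the process did not stop with $H\neq0$, it would converge and show that $F$ is equivalent to $\Delta$, whereas $X$ is smooth. We may therefore assume that $\|H^*\|=\|H\|>0$.

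Now rescale $v_a,v_b,v_c$ by elements of $K^\times$ with product $1$, whose absolute values are general and close to $1$. The induced rescaling of the matrix preserves $\Delta$ and keeps the frame triangular. Afterwards we still have $\|H\|^2<\|H^*\|$, and $H^*$ has a single leading monomial $v_a^iv_b^jv_c^m$.

The series $g_a'$ is the critical value of $F|_{a=1}$ in the variables $b,c,z_a$. For $\Delta$, the critical point is the matrix of rank one with the given entries $z_b,z_c$, and the critical value is $0$. Hence
\[
\|g_a'-H^*(1,z_c,z_b)\|\le\|H\|^2,
\]
and $z_c^jz_b^m$ is the only leading monomial of $g_a'$. By \eqref{eq:four}, $4$ divides $j$ and $m$. The same argument at another vertex shows that $4$ divides $i$. This is impossible, since $i+j+m=6$.
\end{proof}

\begin{corollary}\label{cor:component}
Let $E$ be a smooth plane section, with an integral equation whose reduction $\bar E$ is singular. Two rational points that reduce to smooth points of the same component of $\bar E$ have the same colour.
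\end{corollary}
\begin{proof}
Their difference lies in $\mc N^0$ by Recollection~\ref{rec:neron}(2). If $E$ has additive reduction, the integral points of $\mc N^0$ form a pro-$p$ group. If $E$ has good reduction, the component is a rational curve and maps to a point of $\mc N$, so the difference lies in the kernel of reduction. In both cases it is divisible by $\ell$. If $E$ has multiplicative reduction, the difference is a norm from an unramified extension $L$ over which $E$ is a Tate curve. Apply Theorem~\ref{thm:tate} to $\phi_L$.
\end{proof}

\begin{corollary}\label{cor:surface}
Let $F$ be integral in some frame, and let $\bar S$ be the section of $\bar X$ by a $\PP^3$ of type $0$. Suppose that $\bar S$ is geometrically integral and not a cone.
\begin{enumerate}
\item All smooth $\kappa$-points of $\bar S$ have the same colour.
\item If $\ell=3$, this is also the colour of every $K$-point that reduces to a double point of $\bar S$ whose tangent cone has rank at least $2$.
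\end{enumerate}
\end{corollary}
\begin{proof}
(1) Suppose not. A general plane through a smooth point cuts out a geometrically integral curve. Comparing with a general point, we find such a curve $\bar E$ with two smooth points of different colours. Lift its plane to a general $K$-plane. By Corollary~\ref{cor:component}, $\bar E$ is smooth. By Recollection~\ref{rec:neron}(3), $\phi_L$ is then nonconstant on $\bar E$ for every unramified $L/K$. So we may enlarge $\kappa$ freely.

If $\bar S$ is smooth, we may assume that the $27$ lines on a lift $S$ are rational. Then $S$ is rational and $\Az(S)=0$, a contradiction. Otherwise we may assume that $\bar S$ has a rational double point. The plane through this point and two general points cuts out an integral singular cubic. By Corollary~\ref{cor:component}, the colour is a constant $c$ on a dense open subset, and $3c=0$ by (C1). Any smooth point is collinear with two points of this subset, so its colour is $-2c=c$. This is again a contradiction.

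(2) A general plane through the double point cuts out an integral nodal cubic. The branches of the node are rational, since $\kappa$ has no quadratic extension. A general lift of this plane through the given $K$-point cuts out a Tate curve, which contains lifts of smooth points of $\bar S$. Apply Theorem~\ref{thm:tate}.
\end{proof}

\section{Vanishing in dimension $4$: the prime $3$}

\begin{theorem}\label{thm:three}
If $\ell=3$, then $\phi$ is constant on $X(K)$.
\end{theorem}
\begin{proof}
Suppose that $\phi(P)\ne\phi(P')$. By (C1) and (C2), the line $PP'$ meets $X$ transversally in three points of three different colours. Let $W\subset V$ be the $4$-dimensional space corresponding to $T_P\cap T_{P'}$. In suitable coordinates, with $P=(1:0:0)$ and $P'=(0:1:0)$,
\[
F=x_0x_1(x_0+x_1+\lambda(y))+x_0Q_0(y)+x_1Q_1(y)+G(y),\qquad y\in W.
\]
By (C2), $G$ is anisotropic. Give $W$ the frame of Lemma~\ref{lem:aniso}, and give $x_0,x_1$ radius $1$.

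\emph{Step 1: $F$ is integral.} Let $y\in W$ be general, so that the plane spanned by $P,P',y$ cuts out a smooth curve $E$. Put
\[
r=\max\bigl(|\lambda(y)|,\,|Q_0(y)|^{1/2},\,|Q_1(y)|^{1/2},\,|G(y)|^{1/3}\bigr).
\]
Suppose that $r\in|K^\times|$, and scale $y$ so that $r=1$. The reduction $\bar E$ is transversal to the line $\bar P\bar P'$ at its three points.

If $\bar E$ is singular, Corollary~\ref{cor:component} shows that it consists of three rational lines, one through each of these points. They do not form a triangle, by Theorem~\ref{thm:tate}. Two of them are the tangent lines $x_1=0$ and $x_0=0$, so all three pass through $O=(0:0:1)$. This contradicts $r=1$. So $\bar E$ is smooth.

If $|G(y)|<1$, the tangent lines to $E$ at $P$ and $P'$ meet $E$ again in points that reduce to $O$. Then (C2) and Recollection~\ref{rec:neron}(1) give $\phi(P)=\phi(P')$. So $|G(y)|=1$.

The group $|K^\times|$ is $2$-divisible, so $r\notin|K^\times|$ is possible only if $r=|G(y)|^{1/3}$. Thus $r=|y|$ in all cases. By continuity and Recollection~\ref{rec:frames}(2), $F$ is integral. We have also shown that, if $W_0\ne0$, there is a plane section $E$ through $P,P'$ with smooth reduction of type $0$.

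\emph{Step 2: $W_0=0$.} Suppose that $\dim W_0\ge2$. Take the surface $\bar S$ spanned by $\bar P$, $\bar P'$ and a two-dimensional subspace of $W_0$. It has a smooth plane section, so it is geometrically integral. If it were a cone, its vertex would be rational and would lie in the tangent planes at $\bar P$ and $\bar P'$. It would then be a zero of $G_0$. So Corollary~\ref{cor:surface} applies and gives a contradiction.

Suppose that $\dim W_0=1$. Then $\dim W_j\ge2$ for some $j\ne0$. Let $L/K$ be the unramified cubic extension. By Recollection~\ref{rec:neron}(3), there are $R,R'\in E(L)$ of different colours. The reductions of $T_R$ and $T_{R'}$ are distinct, and are given by linear forms of type $0$. So the reduction of $T_R\cap T_{R'}$ contains $W_j$. The form $G_j$ has a simple zero over the residue field of $L$. It lifts to an $L$-point of $X\cap T_R\cap T_{R'}$, contrary to (C2).

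\emph{Step 3: a twisted cubic.} Now $\{\dim W_1,\dim W_2\}$ is $\{1,3\}$ or $\{2\}$, and
\[
\bar F=x_0x_1(x_0+x_1)+G_1(a)+G_2(b)+x_0B_0(a,b)+x_1B_1(a,b),
\]
where $a\in W_1$, $b\in W_2$, and $B_0,B_1$ are bilinear. The equation
\[
s(s+B_0(a,b))(s+B_1(a,b))=G_1(a)G_2(b)
\]
defines a triple cover $Y$ of $\PP(W_1)\times\PP(W_2)$. We have
\[
\chi(\mc O_Y)=\sum_{i=0}^2\chi(\mc O(-i,-i))\in\{1,2\}.
\]
If $Y(\kappa)$ were empty, no integral subscheme of $Y$ would be geometrically integral. Their normalizations would be defined over extensions of degree divisible by $3$, and d\'evissage would give $3\mid\chi(\mc O_Y)$. So there is a solution $(s,a,b)$ with $a,b\ne0$.

The right-hand side of the equation is then nonzero. Put $\beta=-G_1(a)/(s+B_0(a,b))$ and $\tau=\beta s\ne0$, and replace $b$ by $\beta b$. Then
\[
\tau+G_1(a)+B_0(a,b)=0,\qquad \tau^2+G_2(b)+\tau B_1(a,b)=0.
\]
These equations say that $\bar F$ vanishes on the curve $\gamma(t)=(1,\tau t^3,ta,t^2b)$. Along it,
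\[
\partial\bar F/\partial x_1=1+ut^3,\qquad u=2\tau+B_1(a,b).
\]

\emph{Step 4: perturbing the curve.} Lift $\tau$ and the coordinates of $a,b$ to $K$, and let $t$ have type $1$. Then $\gamma$ becomes a twisted cubic over $K$ with $\|F\circ\gamma\|<1$. For $i=0,1$, choose $\epsilon_i\in\varpi^{-i}K$ with $\|F\circ\gamma\|<|\epsilon_i|<1$. Let $\gamma_i$ be obtained from $\gamma$ by adding $\epsilon_it^i$ to $x_1$. It is defined over $K$, and $\epsilon_i^{-1}F\circ\gamma_i$ has reduction $t^i(1+ut^3)$.

The curve $\gamma_i$ cuts out a cycle of class $3h$ and degree $9$. Its part with $|t|<1$ has degree $i$ and reduces to $\bar P$. Its part with $|t|>1$ has degree congruent to $-i$ modulo $3$ and reduces to $\bar P'$. If $u=0$ there is nothing else, and Lemma~\ref{lem:disc} for $i=1$ gives $\phi(P)=\phi(P')$.

If $u\ne0$, the remaining part is a closed point with residue field $M=K(\sqrt[3]{\tilde u\pi})$, where $\tilde u$ lifts $u$. It is the norm of a point $R_i\in X(M)$, and we may choose $R_0,R_1$ with the same reduction $\bar R$. Lemma~\ref{lem:disc} gives
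\[
\phi_M(R_0)=0,\qquad \phi(P)-\phi(P')+\phi_M(R_1)=0.
\]
Over $M$ all coordinates have type $0$. Over $\bar\kappa$, the point $\bar R$ lies on the surface spanned by $\bar P,\bar P',a,b$, with equation
\[
x_0x_1(x_0+x_1)+c_1v^3+c_2w^3+B(x_0,x_1)vw=0,
\]
where $c_1c_2\neq0$ and $B$ is linear. At $\bar R$ we have $x_0vw\ne0$. The section $v=0$ is smooth, so the surface is integral. It is not a cone, since it is smooth along $x_0=x_1=0$, where a vertex would have to lie.

If $\bar R$ is singular, then $B^2=9c_1c_2vw\ne0$ at $\bar R$. The Hessian in $v,w$ is then $36c_1c_2vw-B^2=3B^2\ne0$. So Corollary~\ref{cor:surface} over $M$ gives $\phi_M(R_0)=\phi_M(R_1)$, whether $\bar R$ is singular or not. Hence $\phi(P)=\phi(P')$, a contradiction.
\end{proof}

\section{Vanishing in dimension $4$: the prime $2$}

In this section $\ell=2$.

\begin{lemma}\label{lem:tangent}
Let $F$ be integral in a frame with coordinates $x_0,x_1$ of type $0$, coordinates $y=(y_1,y_2)$ of a common type of order at most $2$, and a coordinate $u$ whose type has order $2$. Suppose that, when the sixth coordinate is set to zero,
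\[
\bar F=\beta x_0^2x_1+\delta x_0x_1^2+x_0N(y)+\gamma x_1u^2,
\]
with $\beta\gamma\ne0$ and $N$ a nondegenerate quadratic form. Then the point $(1:0:\dots:0)$ has colour $0$.
\end{lemma}
\begin{proof}
Set the sixth coordinate to zero. Solving $F=0$ for $x_1$, we obtain two families of $K$-points of $X$,
\[
R'=(1,x_1',y',0),\qquad R''=(0,x_1'',y'',1),\qquad |y'|,|y''|<1.
\]
Here $x_1'$ is a series in $y'$ whose reduction begins with $-\beta^{-1}N(y')$, and $x_1''$ is a series in $y''$ with reduction $0$. Since $R''$ is normalized by $u=1$, the types of $y'$ and $y''$ differ by the element of order $2$. The series $\Theta=dF_{R''}(R')$ has reduction
\[
\bar\Theta=N(y'')-\gamma\beta^{-1}N(y')+\text{terms of higher degree}.
\]
By the Morse lemma, $\Theta=N_1(y')+N_2(y'')+\epsilon$ in new coordinates, where $|\epsilon|<1$ and $N_1,N_2$ have nondegenerate reductions.

A nondegenerate binary form over $\kappa$ represents every element of $\kappa^\times$. So if $\epsilon\ne0$, one of $N_1,N_2$ represents $-\epsilon$ by a vector of norm $|\epsilon|^{1/2}$; which one depends on the class of $|\epsilon|$ modulo $|K^\times|^2$. In any case $\Theta$ has a zero on the disc. There $R'\in T_{R''}$, so $\phi(R')=0$ by (C2).
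\end{proof}

\begin{theorem}\label{thm:two}
Every point of $X(K)$ has colour $0$.
\end{theorem}
\begin{proof}
Suppose that $\phi(P)=1$. By (C3), $Q=Q_P$ is anisotropic. Completing the square, we write
\[
F=x_0^2x_1+x_0Q(y)+C_3(y)+x_1C_2(y)+x_1^2C_1(y)+x_1^3C_0,
\]
with $y$ in a $4$-dimensional space $W$ and $C_i$ of degree $i$. On the chart $x_1=1$, the discriminant with respect to $x_0$ is
\[
D=Q^2-4(C_3+C_2+C_1+C_0).
\]
A zero of $D$ over $K$ would give a point $R\neq P$ with $P\in T_R$. So $D$ has no zero, by (C2).

By Recollection~\ref{rec:field}, $W$ has a frame with $|Q(y)|=|y|^2$, with two coordinates of type $0$ and two whose type has order $2$. We may translate $y$ by a multiple of $x_1$ and complete the square again. This translates $D$, and adds to $C_3$ an arbitrary linear multiple of $Q$. Doing so over a level, we make $\|C_3\|$ minimal. Put
\[
r=\max_i\|C_i\|^{1/(4-i)}.
\]
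This is positive because $X$ is irreducible, and $r^4\in|K^\times|$. Multiply the radii on $W$ by $r$, give $x_1$ radius $1$ and $x_0$ radius $r^2$, and divide $F$ by a scalar of absolute value $r^4$. Now $F$ and $D$ are integral, and some $\bar C_i$ is nonzero. Moreover,
\begin{equation}\label{eq:nottranslate}
\bar D\text{ is not a translate of }\bar Q^2.
\end{equation}
Indeed, otherwise $\bar Q$ would divide $\bar C_3$. By minimality $\bar C_3=0$, so the translation would be trivial and all $\bar C_i$ would vanish.

\emph{Case 1: $r^2\notin|K^\times|$.} The coordinates on $W$ have types $\pm1\in\Z/4$. Hence $\bar C_3=\bar C_1=0$, and $\bar C_2$ is a bilinear pairing between the two types.

Suppose that $\bar C_0=0$. Then $\bar C_2\ne0$. On a suitable coordinate plane, $\bar D$ begins with a nonzero multiple of the product of the two coordinates. The Morse lemma gives $D=\xi\eta+\epsilon$ there, with $|\epsilon|<1$. So $D$ has a zero, a contradiction.

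Suppose that $\bar C_0\ne0$. The line $y=0$ meets $X$ in $P$ and in two conjugate points $R_0,R_1$ over a ramified quadratic extension $L$. We have $\phi_L(R_0)=\phi_L(R_1)=1$. Over $L$, the coordinates $x_0,x_1$ have type $0$, and the four coordinates on $W$ have the same type, of order $2$. Choose new coordinates $x_0,x_1$ in which $\bar R_0=(1:0)$, $\bar R_1=(0:1)$ and
\[
\bar F=\beta x_0x_1(x_0+x_1)+x_0q_0(y)+x_1q_1(y),\qquad\beta\ne0.
\]
The form $q_i$ is the reduction of $Q_{R_i}$. By (C3) and Hensel's lemma it has no nonsingular zero, so its rank is at most $2$. The nondegenerate form $\bar Q$ is a linear combination of $q_0$ and $q_1$. So both have rank $2$, and their radicals are complementary. Take for $y_1,y_2$ coordinates on the radical of $q_1$, and for $u$ a coordinate along a vector of the radical of $q_0$ on which $q_1\neq0$. Lemma~\ref{lem:tangent} gives $\phi_L(R_0)=0$, a contradiction.

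\emph{Case 2: $r^2\in|K^\times|$.} Now $x_0,x_1$ and two coordinates on $W$ have type $0$. From here on $y$ denotes these two coordinates, and $u$ denotes the other two. With $x=(x_0,x_1,y)$ we have
\[
\bar F=f(x)+q_x(u),\qquad \bar Q=N(y)+N'(u).
\]
Here $N,N'$ are anisotropic binary forms, and $q_x$ is a quadratic form that depends linearly on $x$, with $q_{\bar P}=N'$. The surface $\bar S=\{f=0\}$ is smooth at $\bar P$, with second fundamental form $N$. In particular it is not a cone.

If $\bar S$ is geometrically integral, all its smooth points have colour $1$ by Corollary~\ref{cor:surface}, contrary to (C1). So $\bar S$ is the union of a smooth quadric $Y\ni\bar P$ and a plane $\{l=0\}$ not containing $\bar P$. As $N$ is anisotropic, $Y$ contains no rational line.

Suppose that the plane meets $Y$ in a smooth conic. The plane through $\bar P$ and two rational points of this conic cuts out a conic and a secant line, with rational nodes. A general lift is a Tate curve. By Theorem~\ref{thm:tate} all its rational points have colour $1$, again contrary to (C1).

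So $\{l=0\}$ is tangent to $Y$ at a rational point $Z$, which is the only rational point of the intersection. Applying Corollary~\ref{cor:component} to planes through $\bar P$, we see that all points of $Y(\kappa)\setminus\{Z\}$ have colour $1$. Normalize $l$ so that $l(\bar P)=1$. Then
\[
f=l\cdot\bigl(lx_1+N(y-x_1y_0)\bigr)
\]
for some $y_0$. If $q_x=l(x)N'$ for all $x$, then $\bar D=(N(y-y_0)+N'(u))^2$, contrary to \eqref{eq:nottranslate}. So there is a vector $u_0\neq0$ such that the nonzero linear form $m(x)=q_x(u_0)$ is not proportional to $l$.

The point $(0,u_0)$ is a smooth point of $\bar X$ with tangent hyperplane $\{m=0\}$. Lift it to $R\in X(K)$. If $\{m=0\}$ meets $Y$ in a smooth conic, take a rational point of this conic other than $Z$. It lifts to a $K$-point of $X\cap T_R$, so it has colour $0$ by (C2), a contradiction.

Otherwise $\{m=0\}$ is tangent to $Y$ at a rational point $Z'\ne Z$. Take as new coordinates $x_0=l$, $x_1=m$, and two linear forms $y$ that vanish on the line $ZZ'$. Then $Z'=(1:0:0:0)$ and $f=\beta x_0^2x_1+x_0N''(y)$, with $\beta\neq0$ and $N''$ nondegenerate. Lemma~\ref{lem:tangent}, applied with the coordinate along $u_0$, shows that $Z'$ has colour $0$. This is the final contradiction.
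\end{proof}

\section{Vanishing in higher dimension and over the ground field}

\begin{corollary}\label{cor:constant}
Let $X$ be a smooth cubic hypersurface of dimension at least $4$ over an $\ell$-field $K$. Every homomorphism $\phi\colon\CH_0(X)\to\Z/\ell$ is constant on $X(K)$.
\end{corollary}
\begin{proof}
If $\ell=2$, we add a multiple of the degree to arrange $\phi(h)=0$. Every rational point lies on a smooth linear section of dimension $4$, and Theorem~\ref{thm:two} applies.

Let $\ell=3$ and $P\in X(K)$. The form $Q_P$ is isotropic, because $K$ has no quadratic extension. So $h=3P$, and $\phi$ is a colouring. By (C2), two points of different colours span a line transversal to $X$. By Bertini's theorem this line lies in a smooth linear section of dimension $4$, which contradicts Theorem~\ref{thm:three}.
\end{proof}

We can now prove Theorem~\ref{thm:intro}.

\begin{theorem}\label{thm:main}
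Let $X$ be a smooth cubic hypersurface of dimension at least $4$ over $k$. Then $\Az(X)=0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:basic}(3), it suffices to treat the $\ell$-primary part for $\ell=2,3$. This part injects into $\Az(X_K)$, where $K$ is the fixed field of a Sylow pro-$\ell$ subgroup. The group $\Az(X_K)$ has finite exponent and is a direct summand of $\CH_0(X_K)$. So it is enough to show that every homomorphism $\phi\colon\CH_0(X_K)\to\Z/\ell$ vanishes on it.

Let $x$ be a closed point of $X_K$ with residue field $L$. If $X$ has a $K$-point $P$, apply Corollary~\ref{cor:constant} to the composite of $\phi$ with the norm from $L$. This gives $\phi(x)=\deg(x)\phi(P)$.

If $X$ has no $K$-point, then $\ell=3$ and $F$ is anisotropic. The field $L$ contains a cubic extension $M$ of $K$. By Lemma~\ref{lem:aniso}(3), there is a point $P\in X(M)$ whose norm to $K$ has class $h$. Corollary~\ref{cor:constant} over $L$ gives $\phi(x)=[L:M]\,\phi(h)=\frac{\deg(x)}{3}\phi(h)$.

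In both cases $\phi$ factors through the degree, so it vanishes on $\Az(X_K)$.
\end{proof}

\end{document}
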